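\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\codim}{codim}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\De}{\Delta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}

\title[The Giant Component of the PRA Graph]
{The Giant Component of the Product Replacement Graph of an Arbitrary Finite Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

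\begin{document}

\maketitle

\begin{abstract}
The Product Replacement Graph on the generating $k$-tuples of a finite group $G$ is conjectured to be connected whenever $k$ exceeds the minimal number $d(G)$ of generators.

We prove that there is an absolute constant $C$ such that, for every finite group $G$ and every $k\geq C\,d(G)$, a single connected component contains all but a proportion $2^{-k^2/C}$ of the vertices. The bound on $k$ involves neither the order of $G$ nor the ranks of its composition factors, and it is optimal up to the value of $C$.

The proof relies on the classification of finite simple groups.
\end{abstract}

\footnotetext{2020 {\it Mathematics Subject Classification:} 20D06, 20D60, 20F05, 20P05.}

\section{Introduction}

\subsection{The Product Replacement Graph}
Let $G$ be a non-trivial finite group, and let $d(G)$ be the least size of a generating set. For $k\geq d(G)$, write $V_k(G)$ for the set of $k$-tuples that generate $G$. A \emph{Nielsen move} on $(g_1,\dots,g_k)$ replaces some $g_i$ by $g_ig_j^{\pm1}$ or $g_j^{\pm1}g_i$ with $j\neq i$, exchanges two entries, or inverts an entry. These moves are the edges of a graph $\tilde X_k(G)$ on $V_k(G)$. Keeping only the multiplications gives a subgraph $X_k(G)$.

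The \emph{Product Replacement Algorithm} of \cite{CLMNO} produces random elements of $G$ by running a random walk on $X_k(G)$. The walk never leaves the component in which it starts, so one needs to know how much of the graph this component occupies.

\subsection{$T$-Systems}
A generating $k$-tuple is the same thing as an epimorphism $F_k\to G$, and the components of $\tilde X_k(G)$ are the orbits of $\Aut(F_k)$. The orbits of $\Aut(F_k)\times\Aut(G)$ are the \emph{$T$-systems} of B.H.~Neumann and H.~Neumann \cite{NN}. Thus the components also describe the essentially different presentations of $G$ on $k$ generators. See \cite{P1,Lu2} for surveys.

\subsection{Connectivity and Large Components}
The subject is guided by two conjectures.

\begin{conj}[see \cite{P1,AG}]\label{conj:general}
If $k>d(G)$, then $\tilde X_k(G)$ is connected.
\end{conj}

\begin{conj}[Wiegold]\label{conj:wiegold}
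If $G$ is simple and $k\geq3$, then $\tilde X_k(G)$ is connected.
\end{conj}

Dunwoody \cite{Du} proved Conjecture \ref{conj:general} for solvable groups. Gilman \cite{Gi} and Evans \cite{E} proved Conjecture \ref{conj:wiegold} for $\PSL(2,p)$, $\PSL(2,2^e)$ and the Suzuki groups. Avni and Garion \cite{AG} proved connectivity for simple groups of Lie type of rank $r$ when $k\geq c(r)$, for a rapidly growing function $c$. Bounds on irredundant generating sets give connectivity for $A_n$ when $k\geq n$ \cite{W}, and for groups of Lie type over a field of size $p^e$ when $k$ exceeds a polynomial in $r$ and the number of prime divisors of $e$ \cite{H}. The recent analogues for compact Lie groups \cite{CDM,CV} also need $k$ to grow with the rank.

For the algorithm it is enough that one component contains almost all the vertices. Pak \cite{P2} showed that this holds for large simple groups and $k\geq3$. The reason is that tuples with a redundant entry lie in one component \cite{Gi,E}, and that two random elements almost always generate \cite{Di,KL,LS}. For an arbitrary group, the same reasoning and Lubotzky's bound on the number of random generators \cite{Lu1} give a large component when $k-2d(G)$ is a large multiple of $\log\log|G|$.

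This reasoning cannot give a bound in terms of $d(G)$ alone. For large $n$ the direct power $A_n^{\,n!/8}$ has two generators, but for each fixed $k$ the probability that $k$ random elements generate it tends to zero \cite{KL}. These are the groups that Babai and Pak \cite{BP} identified as an obstacle to the algorithm.

\subsection{Main Theorem}
Suppose that $k\geq2d(G)$, and that some $k-d(G)$ entries of a tuple already generate $G$. By Nielsen moves we can replace the other $d(G)$ entries by a fixed minimal generating tuple, and then replace all remaining entries by $1$. So all such tuples lie in one component, which we call the \emph{main component}.

If $G$ is solvable, the main component is the whole graph \cite{Du}. Otherwise, let $\mu(G)$ be the least order of a non-abelian chief factor of $G$.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $G$ be a non-solvable finite group and let $k\geq C\,d(G)$. Then the proportion of the vertices of $\tilde X_k(G)$ that lie outside the main component is at most
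\[
\max\{2^k,\mu(G)\}^{-k/C}.
\]
In particular, it is at most $2^{-k^2/C}$.
\end{thm}

So, for every finite group, a single $T$-system contains almost all presentations on $C\,d(G)$ generators. The bound on $k$ is optimal up to the constant, since $\tilde X_d((\mathbb Z/p)^d)$ has $(p-1)/2$ components of equal size for odd primes $p$. For a simple group $G$ the exceptional proportion is at most $|G|^{-k/C}$. For $A_n$ and fixed $k$, the argument by random generation gives only a negative power of $n$.

\begin{cor}\label{cor:algorithm}
Let $G$ be a finite group, $k\geq C\,d(G)$ and $0<\eps<1$. Start the lazy random walk on $X_k(G)$ at any generating tuple of length at most $k/2$, padded with identity elements. After $O_k(\log|G|+\log(1/\eps))$ steps, its distribution is within $\eps+2^{-k^2/C}$ of the uniform distribution on all of $V_k(G)$, in total variation.
\end{cor}

We do not prove Conjecture \ref{conj:general} or Conjecture \ref{conj:wiegold}: we show that the other components are small, not that they are absent. Note that an error term tending to zero with $|G|$ would already give connectivity in the same range of $k$. To see this, apply it to $G\times\mathbb Z/p$ for large primes $p$.

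\subsection{Organization}
We descend a chief series, as Dunwoody does. A group with $d$ generators can have about $|T|^{d-1}$ chief factors isomorphic to a simple group $T$. So at each of them the probability of failure must be a high negative power of $|T|$, and we cannot afford to assume that a few random entries generate $T$.

We assume only that they generate a subgroup containing a \emph{seed}, which is a large naturally embedded alternating or classical group. Section \ref{sec:seeds} shows that this fails with very small probability. Section \ref{sec:moves} shows that a seed can be enlarged to the whole chief factor using a bounded number of entries. For this, two disjoint sets of entries take turns improving one another, an idea taken from \cite{E,AG}.

Chief factors whose simple factors are permuted by very large alternating groups are too numerous even for this estimate. That large alternating sections cause such growth is known from the work of Jaikin-Zapirain and Pyber \cite{JP}. We prove in Section \ref{sec:moves} that these factors never obstruct connectivity. In Section \ref{sec:count} we count the remaining ones, and in Section \ref{sec:proof} we prove Theorem \ref{thm:main}.

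Throughout, $c_0,c_1,\dots$ are positive absolute constants, and ``large'' means larger than a suitable absolute constant. Maps act on the left, and $f^x=x^{-1}fx$.

\section{Seeds in Finite Simple Groups}\label{sec:seeds}

\subsection{Quoted Results}
We use the following known facts.

\begin{thm}\label{thm:quoted}\
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item\label{q:two} \cite{AsG,KLST}. Every finite simple group $T$ is generated by two elements, so that $|\Aut T|\leq|T|^2$. There are at most two simple groups of any given order.
\item\label{q:six} \cite{BLS}. Every maximal subgroup of a finite almost simple group is generated by six elements.
\item\label{q:prim} \cite{PS,PyS}. A primitive subgroup of $S_n$ that does not contain $A_n$ has order less than $4^n$. The primitive subgroups of $S_n$ form at most $n^{O(\log n)}$ conjugacy classes.
\item\label{q:class} \cite{As,Li}. Let $I$ be the general linear group of a finite vector space of large dimension, or the isometry group of a non-degenerate unitary, symplectic or quadratic form on it. Let $I^\circ$ be the corresponding quasi-simple group $\SL$, $\SU$, $\Sp$ or $\Omega$. If $I^\circ\leq H\leq I$, and $R$ is a maximal subgroup of $H$ not containing $I^\circ$, then one of the following holds: $R$ is reducible; $|R|\leq|I|^{0.6}$; or $I$ is symplectic in characteristic $2$ and $R$ is an orthogonal group $\mathrm O^\pm$.
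\item\label{q:scott} \cite[p.~328]{Sc}. A subgroup of a direct product of non-abelian simple groups that projects onto every factor is a direct product of full diagonal subgroups. Their supports, called \emph{strips}, partition the set of factors.
\end{enumerate}
\end{thm}

Part (\ref{q:class}) combines Liebeck's bound for the non-geometric maximal subgroups with the orders of the geometric ones, listed in \cite[Chapter 4]{KlL}. The subgroup $R$ there contains the scalars of $H$. Hence, by (\ref{q:six}), it is generated by seven elements.

The rest of this section proves the following proposition.

\begin{prop}\label{prop:seeds}
There are absolute constants $c_0,\ga>0$ such that every non-abelian finite simple group $T$ has a family of subgroups, called \emph{seeds}, with the following properties.
\begin{enumerate}
\item\label{s:cover} There is a collection of at most $|T|^{c_0}$ subgroups, each of index at least $|T|^\ga$, such that every subgroup of $T$ containing no seed lies in one of them.
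\item\label{s:defect} For each seed $P$ there is an integer-valued function $\de$ on the subgroups containing $P$, non-increasing with respect to inclusion, such that for every $S\supseteq P$:
\begin{enumerate}
\item[(a)] If $S\neq T$, there is a proper subgroup $\hat S\supseteq S$ of $T$ such that $\de(S')<\de(S)$ whenever $S'\supseteq S$ and $S'\not\subseteq\hat S$.
\item[(b)] For all $u_1,u_2,u_3\in T$ there are $v_i\in Su_iS$ such that $\de(\langle P,v_1,v_2,v_3\rangle)\leq\de(S)$.
\end{enumerate}
\end{enumerate}
\end{prop}

Suppose first that $T$ is sporadic, alternating of bounded degree, or of Lie type of bounded rank. Let $T$ be the only seed, so that (\ref{s:defect}) is trivial. There are at most $|T|^6$ maximal subgroups. By the lower bounds for character degrees in \cite{LaS}, each has index at least a fixed power of $|T|$. This proves (\ref{s:cover}). It remains to treat classical groups of large dimension and alternating groups of large degree.

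\subsection{Classical Groups}
We replace $T$ by the matrix group $\SL(V)$, $\SU(V)$, $\Sp(V)$ or $\Omega(V)$ that covers it, and subgroups by their preimages. This affects only the constants. A symplectic group in characteristic $2$ is regarded as an orthogonal group of odd dimension, and then $V_0$ denotes the one-dimensional radical of the polar form. In all other cases $V_0=0$. The only $T$-invariant subspaces are $0$, $V_0$ and $V$. Let $n=\dim V$ and let $q$ be the size of the field of scalars, so that $q^{n^2/3}\leq|T|\leq q^{n^2}$.

Consider a decomposition $V=W\oplus Z$. If there is a form, we require that $W$ is non-degenerate for the sesquilinear form and that $Z=W^\perp$. The corresponding \emph{natural subgroup} is $\SL(W)$, $\SU(W)$, $\Sp(W)$ or $\Omega(W)$, acting trivially on $Z$. It is a \emph{seed} if $\dim W\geq0.99n$. Seeds have order at least $|T|^{0.9}$.

We use two standard consequences of the geometry of forms. First, a subspace of dimension $e$ in a non-degenerate space lies in a non-degenerate subspace of dimension at most $2e$. Second, if $E\neq0,V_0,V$ is a subspace and $e=\min\{\dim E,\codim E\}$, then
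\begin{equation}\label{eq:subspace}
[T:\mathrm{Stab}_T(E)]\geq|T|^{c_1e/n}.
\end{equation}
This follows from Witt's lemma, by counting the images of $\lceil e/10\rceil$ independent vectors in $E$ or in its annihilator.

\begin{lem}\label{lem:small.index}
There is an absolute constant $\eps>0$ such that every subgroup $S\leq T$ of index at most $|T|^\eps$ contains a seed.
\end{lem}

\begin{proof}
Let $\eps=\min\{c_1/1000,1/10\}$. We construct a decreasing sequence of seeds $P_j$, on spaces $W_j$, and put $i_j=[P_j:S\cap P_j]$. Begin with a complement $W_0$ to $V_0$, so that $i_0\leq|T|^\eps$.

Suppose that $1<i_j\leq|T|^\eps$. Let $R$ be a maximal subgroup of $P_j$ containing $S\cap P_j$. By Theorem \ref{thm:quoted}(\ref{q:class}), $R$ is the stabilizer of a subspace of $W_j$. Let $e_j\geq1$ be the smaller of its dimension and its codimension in $W_j$. Then $R$ contains a natural subgroup $P_{j+1}$ with $\dim W_{j+1}\geq\dim W_j-2e_j$. Applying \eqref{eq:subspace} to $P_j$, we get
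\[
i_{j+1}\leq[R:S\cap R]=i_j/[P_j:R]\leq i_j\,|T|^{-c_1e_j/2n}.
\]
Hence $e_0+\dots+e_j\leq2\eps n/c_1$. It follows that $\dim W_{j+1}\geq n-1-0.004n$, so $P_{j+1}$ is again a seed. The indices decrease strictly, so eventually $i_j=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:seeds}(\ref{s:cover}) for classical groups]
Put $\eta=\min\{\eps/5,1/1000\}$, and let $S$ contain no seed. If $S$ preserves a subspace of dimension between $\eta n$ and $(1-\eta)n$, we use the stabilizer of this subspace. There are at most $q^{n^2}$ such stabilizers, and \eqref{eq:subspace} bounds their indices.

Otherwise, there is a largest invariant subspace $V_1$ of dimension less than $\eta n$, and a smallest invariant subspace $V_2$ of codimension less than $\eta n$. The module $\bar V=V_2/(V_1\cap V_2)$ is irreducible, of dimension at least $(1-2\eta)n$. If $V$ has a form, then $V_2\subseteq V_1^\perp$, so the sesquilinear form induces a non-zero form on $\bar V$. It is non-degenerate, by irreducibility. Let $I$ be its isometry group, or $I=\GL(\bar V)$ in the linear case. Then $|I|\leq|T|^{1.1}$. Let $\bar S\leq I$ be the image of $S$.

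If $\bar S$ contained $I^\circ$, or a group $\Omega^\pm(\bar V)$ when $T$ is orthogonal in characteristic $2$, then we would have $|S|\geq|T|^{1-5\eta}$. This contradicts Lemma \ref{lem:small.index}. Apply Theorem \ref{thm:quoted}(\ref{q:class}) to a maximal subgroup of $\bar SI^\circ$ containing $\bar S$. If this subgroup is $\mathrm O^\pm(\bar V)$, apply it once more with $I=\mathrm O^\pm(\bar V)$. We find that $\bar S$ lies in a subgroup $R\leq\GL(\bar V)$ that has seven generators and order at most $|T|^{0.66}$.

The elements of $T$ that preserve $V_1\cap V_2$ and $V_2$, and act on $\bar V$ through $R$, form a subgroup containing $S$. Its order is at most $q^{3\eta n^2}|R|\leq|T|^{0.7}$. There are at most $q^{9n^2}$ choices for the two subspaces and for $R$.
\end{proof}

Now fix a seed $P$, with decomposition $V=W\oplus Z$. For $g\in T$, put $Z_g=\{z\in Z:gz\in Z\}$.

\begin{lem}\label{lem:generic}
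For all $g,u\in T$ there is $p\in P$ such that $Z_{upg}=Z_g\cap Z_{ug}$.
\end{lem}

\begin{proof}
Let $\pi$ be the projection onto $W$ along $Z$. Put $E=\pi(gZ)$ and $E'=W\cap(u^{-1}Z+Z)$. Then $\dim E+\dim E'\leq0.03n$.

There is $p\in P$ with $pE\cap E'=0$. This is clear in the linear case. Otherwise, put $E+E'$ inside a non-degenerate $W'\subseteq W$ of dimension at most $0.06n$. The orthogonal complement of $W'$ in $W$ contains an isometric copy of $W'$, and by Witt's lemma some $p\in P$ maps $W'$ onto it.

If $z\in Z_{upg}$, then $pgz\in u^{-1}Z$. Hence $p\pi(gz)=\pi(pgz)$ lies in $pE\cap E'=0$, and so $gz\in Z$. For $z\in Z_g$ we have $upgz=ugz$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:seeds}(\ref{s:defect}) for classical groups]
For $S\supseteq P$, let $B(S)$ be the largest $S$-invariant subspace of $Z$. Let $B^*(S)$ be the largest $S$-invariant subspace of the annihilator of $W$ in $V^*$. Define
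\[
\de(S)=\dim B(S)+\dim B^*(S).
\]

(a) Let $\hat S$ be the stabilizer of both $B(S)$ and $B^*(S)$. We need only show that $\hat S\neq T$ if $S\neq T$. Since $|S|\geq|T|^{0.9}$, Theorem \ref{thm:quoted}(\ref{q:class}) shows that $S$ preserves a subspace $E\neq0,V_0,V$. (When $V_0\neq0$, the subgroups $\mathrm O^\pm$ are stabilizers of hyperplanes of $V$.) As $P$ is irreducible on $W$ and trivial on $Z$, either $E\subseteq Z$ or $E\supseteq W$. In the first case $B(S)\not\subseteq V_0$, and in the second $B^*(S)\neq0$. In both cases $\hat S\neq T$.

(b) Note that $B(S)=\bigcap_{g\in S}Z_g$. Choose $g\in S$ with $Z_g$ of least dimension. If some $z\in Z_g$ is not in $B(S)$, then $ugz\notin Z$ for some $u\in S$, and Lemma \ref{lem:generic} gives an element $upg\in S$ with $Z_{upg}\subsetneq Z_g$. Therefore $Z_g=B(S)$.

Applying the lemma again, we get $v_1=u_1pg\in u_1S$ with $Z_{v_1}\subseteq B(S)$. Hence $B(S')\subseteq B(S)$ for every $S'$ that contains $P$ and $v_1$. The same argument in $V^*$ gives $v_2\in u_2S$ such that $B^*(S')\subseteq B^*(S)$ for every $S'$ that contains $P$ and $v_2$. Take $v_3=u_3$.
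\end{proof}

\subsection{Alternating Groups}
Let $T=A_n$ with $n$ large. The stabilizer of a subset has index at most $2^n$, so here we have to allow much smaller seeds. A \emph{seed} is a subgroup $\Alt(\De)$ with $|\De|\geq n^{0.99}$.

\begin{proof}[Proof of Proposition \ref{prop:seeds}(\ref{s:cover}) for alternating groups]
Let $S$ contain no seed. In each orbit of size at least $2$, choose a system of blocks that are minimal among the blocks of size at least $2$; the whole orbit is allowed as a block. The stabilizer of each block acts primitively on it. Call a block $\beta$ \emph{giant} if $|\beta|\geq n^{0.99}$ and this action contains $\Alt(\beta)$. There are at most $n^{0.01}$ giant blocks.

Let $K$ be the last term of the derived series of the subgroup that stabilizes every giant block. This subgroup is normal in $S$, of index at most $\lfloor n^{0.01}\rfloor!$, so $K$ induces $\Alt(\beta)$ on each giant block $\beta$. By Theorem \ref{thm:quoted}(\ref{q:scott}), the giant blocks are partitioned into strips. Divide the points into five $S$-invariant sets:
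\begin{itemize}
\item $\Omega_1$, the fixed points;
\item $\Omega_2$, the union of the blocks of size less than $n^{0.99}$;
\item $\Omega_3$, the union of the other non-giant blocks;
\item $\Omega_4$, the union of the giant blocks in strips of length at least $2$;
\item $\Omega_5$, the union of the other giant blocks.
\end{itemize}

Suppose that $|\Omega_5|\geq0.8n$. On $\Omega_5$, the group $K$ induces the full product of the groups $\Alt(\beta)$. This product has order greater than $n^{0.2n}$, so $K$ does not act faithfully on the complement of $\Omega_5$. The kernel is a non-trivial normal subgroup of the product, so it contains a seed. This is a contradiction. Hence $U=\Omega_i$ has at least $n/20$ points, for some $i\leq4$.

In each case $S$ preserves a structure on $U$ that has at most $n^{0.995|U|}$ automorphisms.

If $i=1$, the structure is a linear order.

If $i=2$, it is the partition into blocks, whose sizes lie between $2$ and $n^{0.99}$. If $i=4$, it is the partition that groups together points with the same stabilizer in $K|_{\Omega_4}$. Isomorphisms between large alternating groups are induced by bijections, so the sizes of these parts are the lengths of the strips, and lie in the same range. In both cases, $j$ parts of size $b$ contribute $(b!)^jj!\leq(bn^{1/b})^{bj}\leq n^{0.995bj}$ automorphisms.

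If $i=3$, the structure consists of the blocks together with the primitive groups induced on them. The normalizers of these groups are again primitive and do not contain the alternating group. So there are at most $5^{|U|}$ automorphisms, by Theorem \ref{thm:quoted}(\ref{q:prim}).

Since $n!/(n-|U|)!\geq(n/e)^{|U|}$, the stabilizer in $T$ of $U$ and its structure has index at least $n^{n/10^4}$. By Theorem \ref{thm:quoted}(\ref{q:prim}) again, there are $n^{O(n)}$ structures in all.
\end{proof}

For a permutation group $H$, consider the equivalence relation generated by the supports of the $3$-cycles in $H$. We call its classes the \emph{classes of $H$}. They are permuted by $H$, and $H$ contains the alternating group on each of them.

\begin{lem}\label{lem:young}
Let $\De_1,\dots,\De_s$ be disjoint sets of size at least $n^{0.99}$, and let $Y=\prod_i\Alt(\De_i)$. For all $u_1,u_2,u_3\in A_n$ there are $v_j\in Yu_jY$ such that $\langle v_1,v_2,v_3\rangle\supseteq Y$.
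\end{lem}

\begin{proof}
Note that $s\leq n^{0.01}$.

{\bf Step 1.} {\em Let $u$ be a permutation and let $R_0$ be a set of at most $n^{0.7}$ points. There are $v\in uY$ and disjoint sets $R_1,\dots,R_s$, disjoint from $R_0$ and of total size at most $n^{0.7}$, such that for each $i$ some power $\sigma_i$ of $v$ has support $R_i$ and has a cycle $\Gamma_i\subseteq\De_i$ of length at least $n^{0.6}$.}

Start with $v=u$, and treat $i=1,\dots,s$ in turn, marking some cycles of $v$ at each stage. At stage $i$, let $\De'$ be the set of points of $\De_i$ outside the marked cycles. Multiply $v$ by an element of $\Alt(\De')$ so that its first return map to $\De'$ is the identity or a transposition. This does not change the marked cycles. Now at least $n^{0.99}/2$ unmarked cycles meet $\De_i$ in exactly one point. At least $n^{0.99}/4$ of them avoid $R_0$ and have length at most $8n^{0.01}$. Among these, mark $\lceil2n^{0.6}\rceil$ cycles that have a common length $w_i$. The total size of the marked cycles remains $O(n^{0.62})$.

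After the last stage, at most $n^{0.4}$ primes $\ell\geq n^{0.6}$ divide the length of a cycle of $v$. So we can choose distinct primes $\ell_1,\dots,\ell_s\in[n^{0.6},2n^{0.6}]$ that divide none of these lengths. Take $\ell_i$ of the cycles marked at stage $i$, and let $\Gamma_i$ be the set of their points in $\De_i$. Multiply $v$ by an $\ell_i$-cycle on $\Gamma_i$, for every $i$. The chosen cycles fuse into one cycle $R_i$ of length $\ell_iw_i$, and this is the only cycle whose length is divisible by $\ell_i$. A power of $v$ of order $\ell_i$ is the required $\sigma_i$.

{\bf Step 2.} {\em There are $v_1,v_2$ such that each $\De_i$ has a subset $\Gamma_i$ of size at least $n^{0.6}$ lying in one class of $\langle v_1,v_2\rangle$.}

Apply Step 1 to $u_1$, obtaining $v_1,R_i,\sigma_i,\Gamma_i$. Then apply it to $u_2$ with $R_0=\bigcup R_i$, obtaining $v_2,R_i',\sigma_i',\Gamma_i'$. Choose $a_i\in\Gamma_i$, $a_i'\in\Gamma_i'$, and a point $a_i''\in\De_i$ outside all the sets $R_j$ and $R_j'$. Conjugate $v_2$ by the product of the $3$-cycles $(a_i'\ a_i\ a_i'')$, so that $a_i'$ is replaced by $a_i$ in the support of $\sigma_i'$.

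The supports of $\sigma_i$ and $\sigma_i'$ now meet only in $a_i$. As in Bochert's classical argument, their commutator is a $3$-cycle. It moves two consecutive points of $\Gamma_i$ and one point outside $R_i$. Its conjugates by the powers of $\sigma_i$ put all of $\Gamma_i$ in one class.

{\bf Step 3.} {\em The choice of $v_3$.}

Choose $v\in u_3Y$ with as few cycles as possible. Multiplication by a $3$-cycle fuses any three cycles that contain its points, so each $\De_i$ meets at most two cycles of $v$.

Let $D=\bigcup\De_i$, and for $x\in D$ let $w(x)\geq1$ be the first return time of $x$ to $D$. Since $\sum_xw(x)\leq n$, the function $w$ takes at most $\sqrt{2n}$ values. Say that $x$ has \emph{type} $(i,j,w)$ if $x\in\De_i$, $w(x)=w$ and $v^wx\in\De_j$. For each type that occurs, select one point $x$ of this type, together with $v^wx$. Select also one point of $D$ on each cycle that meets $D$. We have selected $O(n^{0.52})$ points. After conjugating $v$ by an element of $Y$, we may assume that all the selected points of $\De_i$ lie in $\Gamma_i$. Let $v_3=v$.

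Let $E_i$ be the class of $\langle v_1,v_2,v_3\rangle$ that contains $\Gamma_i$. If the type $(i,j,w)$ occurs, the selected pair shows that $v^wE_i=E_j$. Call a point of $\De_i$ \emph{good} if it lies in $E_i$. We have just seen that the first return map to $D$ sends good points to good points. Each of its cycles contains a selected point, which is good. Hence $\De_i\subseteq E_i$ for all $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:seeds}(\ref{s:defect}) for alternating groups]
Let $Y(S)$ be the product of the alternating groups on those classes of $S$ that have size at least $n^{0.99}$, and put $\de(S)=[T:Y(S)]$. Then $Y(S)$ is a non-trivial normal subgroup of $S$, and it increases with $S$. For (a), let $\hat S$ be its normalizer, which is proper since $T$ is simple. Part (b) is Lemma \ref{lem:young}.
\end{proof}

\section{Nielsen Moves over a Minimal Normal Subgroup}\label{sec:moves}

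\subsection{Notation}
In this section $G$ is a finite group with a minimal normal subgroup $M$, and
\begin{equation}\label{eq:tuple}
(x_1,\dots,x_d,t_1,\dots,t_m),\qquad t_1,\dots,t_m\in M,\quad m\geq11,
\end{equation}
is a generating tuple. Put $X=\langle x_1,\dots,x_d\rangle$, so that $XM=G$. For $J\subseteq\{1,\dots,m\}$, let
\[
U_J=\langle X,\ t_j:j\in J\rangle\cap M.
\]
This group is generated by $X\cap M$ and the $X$-conjugates of the $t_j$ with $j\in J$. The groups $U_{\{i\}}$ together generate $M$.

A \emph{twist} replaces $t_i$ by an element of $U_Jt_iU_J$, where $i\notin J$. It is a product of Nielsen moves, and it preserves the form \eqref{eq:tuple}.

Until Proposition \ref{prop:step}, we assume that $M=T_1\times\dots\times T_N$, with all $T_\om$ isomorphic to a non-abelian simple group $T$. The group $X$ permutes the factors transitively. We write $f(\om)$ for the component of $f\in M$ in $T_\om$, and $S_J$ for the projection of $U_J$ to $T_1$.

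\subsection{From One Factor to All Factors}

\begin{lem}\label{lem:strips}
Suppose that $S_J=T_1$ for some $J$ with $|J|\leq m-2$. Then, after twists, $U_J=M$ for some $J$ with $|J|=5$.
\end{lem}

\begin{proof}
We can twist two entries outside $J$ so that their first components generate $T_1$. So we may assume that $|J|=5$. By transitivity, $U_J$ projects onto every factor, and so it is a product of full diagonal subgroups on some number $\nu$ of strips. Choose the tuple, among all those reachable by twists, and the $5$-element set $J$ with $S_J=T_1$, so that $\nu$ is as large as possible.

Suppose that $\nu<N$. Then some $t_i$ is not in $U_J$, and $U'=U_{J\cup\{i\}}$ has $\nu'>\nu$ strips. Let $J'$ be a set of five indices disjoint from $J\cup\{i\}$. Twist two of the entries in $J'$ by $U'$ so that their first components generate $T_1$. Multiply the other three by independent uniformly random elements of $U'$. We show that, with positive probability, $U_{J'}$ has at least $\nu'$ strips. This contradicts the choice of $\nu$.

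Choose one factor from each strip of $U'$. If $U_{J'}$ has fewer than $\nu'$ strips, then there are two chosen factors $T_\om,T_{\om'}$ and an isomorphism $\alpha$ between them such that $f(\om')=\alpha(f(\om))$ for all $f\in U_{J'}$. Fix $\om,\om',\alpha$, and let $t_ju$ be one of the three random entries. The components of $u$ on the $\nu'$ strips of $U'$ are independent and uniform.

For each $x\in X$, the equation for $f=(t_ju)^x$ gives a bijective relation between the components of $u$ on two different strips. By transitivity, these pairs of strips form a graph without isolated vertices. A spanning forest of this graph has at least $\nu'/2$ edges, so the equations hold with probability at most $|T|^{-\nu'/2}$. The total probability of failure is therefore at most
\[
\binom{\nu'}2|\Aut T|\,|T|^{-3\nu'/2}\leq\binom{\nu'}2|T|^{2-3\nu'/2}<1.\qedhere
\]
\end{proof}

\subsection{Growing a Seed}

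\begin{lem}\label{lem:grow}
Suppose that $S_{J_0}$ contains a seed $P$ of $T_1$, where $|J_0|\leq m-7$. Then, after twists, $S_{J_0\cup J}=T_1$ for some $J$ with $|J|=3$.
\end{lem}

\begin{proof}
Let $\de$ be the function attached to $P$ in Proposition \ref{prop:seeds}. We use only twists of entries outside $J_0$. Choose a tuple reachable in this way, and a set $J$ of three indices outside $J_0$, so that $S=S_{J_0\cup J}$ has the least possible value of $\de$.

Suppose that $S\neq T_1$. The groups $S_{\{i\}}$ generate $T_1$, so one of them is not contained in $\hat S$. Then $S'=S_{J_0\cup J\cup\{i\}}$ satisfies $\de(S')<\de(S)$. Let $J'$ be a set of three further indices, and let $u_1,u_2,u_3$ be the first components of the corresponding entries. By twisting with $U_{J_0\cup J\cup\{i\}}$, we can replace each $u_j$ by any element of $S'u_jS'$. So Proposition \ref{prop:seeds}(\ref{s:defect})(b) lets us arrange that $\de(S_{J_0\cup J'})\leq\de(S')<\de(S)$. This is a contradiction.
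\end{proof}

\subsection{Wide Factors}

\begin{defn}\label{defn:wide}
The subgroup $M$ is \emph{wide} if there are subgroups $N_G(T_1)\leq H'<H\leq G$ such that $H$ acts on the cosets of $H'$ as $A_u$ or $S_u$, and
\[
u\geq(b|T|)^3,\qquad\text{where } b=[H':N_G(T_1)].
\]
A non-abelian chief factor $G_1/G_2$ of $G$ is wide if it is wide in $G/G_2$.
\end{defn}

\begin{lem}\label{lem:wide}
If $M$ is wide, then, after twists, $S_{\{i\}}=T_1$ for some $i$.
\end{lem}

\begin{proof}
Let $E_1\cong T^b$ be the product of the $H'$-conjugates of $T_1$, and let $E_1,\dots,E_u$ be its $H$-conjugates. They involve disjoint sets of simple factors, and $X\cap H$ permutes them as $A_u$ or $S_u$. Write $f[j]$ for the component of $f\in M$ in $E_j$.

Put $z=(b|T|)^2$, so that $u\geq60z$ and $|E_1|\leq2^z$. Choose a prime $\ell$ with $z<\ell<2z$. It does not divide $|\Aut E_1|=|\Aut T|^b\,b!$. Every $\ell$-cycle on $\{1,\dots,u\}$ is induced by an element of $X\cap H$ of $\ell$-power order, and such an element centralizes every $E_j$ that it normalizes. For each $j\neq1$, fix an element $g_j$ of this kind with $E_j^{g_j}=E_1$.

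For an $X$-invariant subgroup $U\leq M$ and a set $A\subseteq\{2,\dots,u\}$ of size $2z$, define
\[
D(U)=\{f[1]:f\in U,\ f[j]=1\text{ for all }j\in A\}.
\]
This subgroup of $E_1$ does not depend on $A$. Indeed, the lifts of the $\ell$-cycles that fix $1$ generate a subgroup of $X$ that centralizes $E_1$ and induces $A_{u-1}$ on the other indices. It follows that $D(U)$ is normalized by $X\cap H'$. It is also normalized by the projection of $U$ to $E_1$.

For $f\in U$, the element $f^{-1}f^{g_j}$ has a non-trivial component in at most $\ell$ of the groups $E_1,\dots,E_u$. Therefore
\begin{equation}\label{eq:difference}
\partial_j(f):=f[1]^{-1}f[j]^{g_j}\in D(U).
\end{equation}

We claim that \emph{if $i\notin J$, then after a twist of $t_i$ we have $D(U_{\{i\}})\supseteq D(U_J)$}.

Fix $A$ as above. Let $j\in A$ and $y\in D(U_J)$. Since $D(U_J)$ does not depend on the set used to define it, conjugation by $g_j^{-1}$ gives an element $p\in U_J$ with $p[j]^{g_j}=y$ and with trivial components at the other indices in $A\cup\{1\}$. Taking products, we can find $p\in U_J$ for which $p[1]=1$ and the elements $y_j=p[j]^{g_j}$, $j\in A$, are arbitrarily prescribed in $D(U_J)$.

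Since $|E_1|\leq2^z$, there is a subset $A'\subseteq A$ of size $z$ such that the $\partial_j(t_i)$ with $j\in A'$ generate the same group as those with $j\in A$. Prescribe $y_j=1$ for $j\in A'$, and let the other $z$ elements $y_j$ generate $D(U_J)$. Then $\partial_j(t_ip)=\partial_j(t_i)y_j$, so these elements generate a group containing $D(U_J)$. The claim follows from \eqref{eq:difference}.

Now choose the tuple, among all those reachable by twists, and an index $i_0$, so that $D=D(U_{\{i_0\}})$ has the largest possible order. By the claim, $D(U_{\{i_0,i\}})=D$ for every $i$. The groups $U_{\{i_0,i\}}$ generate $M$, so $D$ is normal in $E_1$. It is also invariant under $X\cap H'$, which is transitive on the simple factors of $E_1$. Hence $D=1$ or $D=E_1$.

If $D=1$, then by \eqref{eq:difference} all the groups $U_{\{i_0,i\}}$ lie in $\{f:f[1]=f[2]^{g_2}\}$, which is a proper subgroup of $M$. This is impossible. So $D=E_1$, and in particular $S_{\{i_0\}}=T_1$.
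\end{proof}

\subsection{Reaching the Main Component}

\begin{prop}\label{prop:step}
Suppose that $d\geq d(G)$ and $m\geq\max\{d+5,11\}$. The generating tuple \eqref{eq:tuple} lies in the main component in each of the following cases:
\begin{enumerate}
\item $M$ is abelian;
\item $M\cong T^N$ is non-abelian and $|T|\leq2^{m-2}$;
\item $M$ is non-abelian and wide;
\item $M$ is non-abelian and $S_J$ contains a seed, for some $J$ with $|J|\leq m-7$.
\end{enumerate}
\end{prop}

\begin{proof}
It is enough to reach a tuple in which $U_J=M$ for some $J$ with $|J|\leq5$. Then at most $d+5\leq m$ entries generate $G$.

In case (1), each $U_{\{i\}}$ is normal in $XM=G$, so one of them equals $M$. In case (2), a proper subgroup $S_J$ can always be enlarged by adding one index to $J$, so $S_J=T_1$ for some $J$ with $|J|\leq\log_2|T|$. In cases (3) and (4), Lemmas \ref{lem:wide} and \ref{lem:grow} give $S_J=T_1$ with $|J|\leq m-2$. In the last three cases we conclude by Lemma \ref{lem:strips}.
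\end{proof}

\section{Counting Chief Factors}\label{sec:count}

The following count is in the spirit of \cite{JP}.

\begin{lem}\label{lem:count}
Let $G$ be generated by $d$ elements, and let $T$ be a non-abelian simple group. A chief series of $G$ has at most $|T|^{c_2dN}$ factors that are isomorphic to $T^N$ and are not wide.
\end{lem}

\begin{proof}
Different non-abelian factors of a chief series have different centralizers in $G$. Let $M\cong T^N$ be a chief factor, and let $K\leq G$ be the normalizer of one of its simple factors. Then $C_G(M)$ is the core in $G$ of the kernel of the resulting homomorphism $K\to\Aut T$. The group $K$ has index $N$, so it is generated by $dN$ elements, and it has at most $|T|^{2dN}$ homomorphisms to $\Aut T$. It remains to count the possible subgroups $K$.

Choose a chain $G=H_0>H_1>\dots>H_s=K$ in which each term is maximal in the preceding one. Put
\[
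n_i=[G:H_i],\qquad u_i=n_i/n_{i-1},\qquad b_i=N/n_i.
\]
There are at most $2^N$ possible sequences $(n_i)$. Fix one of them, and suppose that $H_{i-1}$ has been chosen. It is generated by $dn_{i-1}$ elements, and $H_i$ is a point stabilizer in a primitive action of $H_{i-1}$ of degree $u_i$.

If the image of this action contains $A_{u_i}$, then $u_i<(b_i|T|)^3$, because $M$ is not wide. The number of such subgroups $H_i$ is at most
\[
(u_i!)^{dn_{i-1}}\leq(b_i|T|)^{3dn_i}.
\]
By Theorem \ref{thm:quoted}(\ref{q:prim}), the number of the other subgroups $H_i$ is at most
\[
u_i^{O(\log u_i)}\,4^{u_idn_{i-1}}\leq c_3^{\,dn_i}.
\]
So there are at most $(b_i|T|)^{c_4dn_i}$ choices for $H_i$. The logarithm of the number of chains is at most
\[
N\log2+c_4\,dN\sum_{i=1}^s\frac{\log(b_i|T|)}{b_i}.
\]
The $b_i$ are positive integers with $b_{i-1}\geq2b_i$. Hence the last sum is $O(\log|T|)$.
\end{proof}

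\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We use Gasch\"utz's lemma \cite{Gas} in the following form. If $j\geq d(G)$ and $Q$ is a quotient of $G$, then every generating $j$-tuple of $Q$ has the same, positive, number of lifts that generate $G$.

Let $c_0$ and $\ga$ be as in Proposition \ref{prop:seeds}, and put $h=\lceil(c_0+1)/\ga\rceil$.

\subsection{One Chief Factor}

\begin{prop}\label{prop:one.factor}
Let $M$ be a minimal normal subgroup of a finite group $G$. Let $d\geq d(G)$ and $k=d+m$, where $m\geq\max\{d+5,h+7,11\}$. Let $\rho$ be the probability that a uniformly random element of $V_k(G)$ is outside the main component, although its image in $V_k(G/M)$ is in the main component. Then $\rho=0$ in cases {\rm(1)--(3)} of Proposition \ref{prop:step}, and in all cases
\[
\rho\leq|M|^{\,d-\lfloor m/h\rfloor}.
\]
\end{prop}

\begin{proof}
Fix a generating $d$-tuple $(a_1,\dots,a_d)$ of $G/M$. Any tuple in the main component of $\tilde X_k(G/M)$ is taken to $(a_1,\dots,a_d,1,\dots,1)$ by some sequence of Nielsen moves. The same sequence is a bijection between the generating lifts of these two tuples, and it preserves the components of $\tilde X_k(G)$. So $\rho$ is at most the proportion of the generating lifts of $(a_1,\dots,a_d,1,\dots,1)$ that lie outside the main component. These lifts have the form \eqref{eq:tuple}, and the first assertion follows.

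Now let $M\cong T^N$ be non-abelian. By Gasch\"utz's lemma, some lift $(x_1,\dots,x_d)$ generates $G$. Hence there are at least $|M|^m$ generating lifts.

Fix any one of the $|M|^d$ lifts $(x_1,\dots,x_d)$, and choose $t_1,\dots,t_m\in M$ independently and uniformly. Define $X$ and $S_J$ as in Section \ref{sec:moves}. For each $\om$, choose $y_\om\in X$ with $T_\om^{y_\om}=T_1$. If $|J|=h$, the elements
\[
t_j(\om)^{y_\om},\qquad j\in J,\quad1\leq\om\leq N,
\]
are $hN$ independent uniform elements of $T_1$, and they lie in $S_J$. By Proposition \ref{prop:seeds}(\ref{s:cover}), the probability that $S_J$ contains no seed is at most
\[
|T|^{c_0-\ga hN}\leq|T|^{-N}=|M|^{-1}.
\]
These events are independent for disjoint sets $J$. By Proposition \ref{prop:step}(4), a generating lift outside the main component satisfies all of them, for $\lfloor m/h\rfloor$ disjoint sets. So there are at most $|M|^{d+m-\lfloor m/h\rfloor}$ such lifts.
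\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $d=d(G)$ and $m=k-d$, and fix a chief series $G=G_0>G_1>\dots>G_s=1$. If $C$ is large enough and $k\geq Cd$, then $m$ satisfies the hypothesis of Proposition \ref{prop:one.factor}, and
\[
m-2\geq k/2,\qquad\lfloor m/h\rfloor-d-c_2d\geq\kappa,\qquad\text{where }\kappa:=k/2h\geq8.
\]

Choose a uniformly random element of $V_k(G)$. By Gasch\"utz's lemma, its image in $G/G_i$ is uniform on $V_k(G/G_i)$. If it lies outside the main component, then for some $i$ its image in $G/G_{i-1}$ is in the main component and its image in $G/G_i$ is not. By Proposition \ref{prop:one.factor}, the probability of this is at most
\[
\sum_M|M|^{\,d-\lfloor m/h\rfloor},
\]
where $M\cong T^N$ runs over the non-abelian factors of the series that are not wide and satisfy $|T|>2^{m-2}$. Each of these factors has order at least
\[
x_0:=\max\{2^k,\mu(G)\}^{1/2}.
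\]

By Lemma \ref{lem:count}, the factors of a given isomorphism type $M$ contribute at most $|M|^{-\kappa}$. By Theorem \ref{thm:quoted}(\ref{q:two}), there are at most $x$ isomorphism types $T^N$ of order $x$. So the probability is at most
\[
\sum_{x\geq x_0}x^{1-\kappa}\leq x_0^{-\kappa/2}\sum_{x\geq2}x^{-3}\leq\max\{2^k,\mu(G)\}^{-k/8h}.
\]
Taking $C\geq8h$ completes the proof. \qed

\subsection{Proof of Corollary \ref{cor:algorithm}}
The starting tuple lies in the main component. The edges of $X_k(G)$ come from generators of a subgroup of index $2$ in $\Aut(F_k)$. Inverting an identity entry fixes the starting tuple and lies outside this subgroup. So the component of this tuple in $X_k(G)$ is the whole main component.

For $k\geq6$, the group $\Aut(F_k)$ has Kazhdan's property (T) \cite{KKN}. As Lubotzky and Pak showed \cite{LP}, it follows that the components of $X_k(G)$ have a spectral gap that depends only on $k$. They have at most $|G|^k$ vertices. So after $O_k(\log|G|+\log(1/\eps))$ steps, the lazy walk is within $\eps$ of the uniform distribution on the main component. By Theorem \ref{thm:main}, or by \cite{Du} if $G$ is solvable, this distribution is within $2^{-k^2/C}$ of the uniform distribution on $V_k(G)$. \qed

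\begin{thebibliography}{CLMNO}

\bibitem[As]{As} M. Aschbacher, On the maximal subgroups of the finite classical groups, \textit{Invent. Math.} \textbf{76} (1984), 469--514.

\bibitem[AsG]{AsG} M. Aschbacher, R. Guralnick, Some applications of the first cohomology group, \textit{J. Algebra} \textbf{90} (1984), 446--460.

\bibitem[AG]{AG} N. Avni, S. Garion, Connectivity of the product replacement graph of simple groups of bounded Lie rank, \textit{J. Algebra} \textbf{320} (2008), 945--960.

\bibitem[BP]{BP} L. Babai, I. Pak, Strong bias of group generators: an obstacle to the ``product replacement algorithm'', \textit{J. Algorithms} \textbf{50} (2004), 215--231.

\bibitem[BLS]{BLS} T.C. Burness, M.W. Liebeck, A. Shalev, Generation and random generation: from simple groups to maximal subgroups, \textit{Adv. Math.} \textbf{248} (2013), 59--95.

\bibitem[CDM]{CDM} S. Cantat, C. Dupont, F. Martin-Baillon, Rigidity of the dynamics of $\Aut(F_n)$ on representations into a compact group, arXiv:2603.09456.

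\bibitem[CLMNO]{CLMNO} F. Celler, C.R. Leedham-Green, S. Murray, A. Niemeyer, E.A. O'Brien, Generating random elements of a finite group, \textit{Comm. Algebra} \textbf{23} (1995), 4931--4948.

\bibitem[CV]{CV} T. Cohen, I. Vigdorovich, On the maximal size of irredundant generating sets in Lie groups and algebraic groups, arXiv:2603.09640.

\bibitem[Di]{Di} J.D. Dixon, The probability of generating the symmetric group, \textit{Math. Z.} \textbf{110} (1969), 199--205.

\bibitem[Du]{Du} M.J. Dunwoody, Nielsen transformations, in: \textit{Computational Problems in Abstract Algebra}, Pergamon, Oxford, 1970, 45--46.

\bibitem[E]{E} M.J. Evans, $T$-systems of certain finite simple groups, \textit{Math. Proc. Cambridge Philos. Soc.} \textbf{113} (1993), 9--22.

\bibitem[Gas]{Gas} W. Gasch\"utz, Zu einem von B.H. und H. Neumann gestellten Problem, \textit{Math. Nachr.} \textbf{14} (1955), 249--252.

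\bibitem[Gi]{Gi} R. Gilman, Finite quotients of the automorphism group of a free group, \textit{Canad. J. Math.} \textbf{29} (1977), 541--551.

\bibitem[H]{H} S. Harper, The maximal size of a minimal generating set, \textit{Forum Math. Sigma} \textbf{11} (2023); arXiv:2303.09509.

\bibitem[JP]{JP} A. Jaikin-Zapirain, L. Pyber, Random generation of finite and profinite groups and group enumeration, \textit{Ann. of Math.} \textbf{173} (2011), 769--814.

\bibitem[KKN]{KKN} M. Kaluba, D. Kielak, P.W. Nowak, On property (T) for $\Aut(F_n)$ and $\SL_n(\mathbb Z)$, \textit{Ann. of Math.} \textbf{193} (2021), 539--562.

\bibitem[KL]{KL} W.M. Kantor, A. Lubotzky, The probability of generating a finite classical group, \textit{Geom. Dedicata} \textbf{36} (1990), 67--87.

\bibitem[KLST]{KLST} W. Kimmerle, R. Lyons, R. Sandling, D.N. Teague, Composition factors from the group ring and Artin's theorem on orders of simple groups, \textit{Proc. London Math. Soc.} \textbf{60} (1990), 89--122.

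\bibitem[KlL]{KlL} P. Kleidman, M.W. Liebeck, \textit{The Subgroup Structure of the Finite Classical Groups}, Cambridge University Press, 1990.

\bibitem[LaS]{LaS} V. Landazuri, G.M. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, \textit{J. Algebra} \textbf{32} (1974), 418--443.

\bibitem[Li]{Li} M.W. Liebeck, On the orders of maximal subgroups of the finite classical groups, \textit{Proc. London Math. Soc.} \textbf{50} (1985), 426--446.

\bibitem[LS]{LS} M.W. Liebeck, A. Shalev, The probability of generating a finite simple group, \textit{Geom. Dedicata} \textbf{56} (1995), 103--113.

\bibitem[Lu1]{Lu1} A. Lubotzky, The expected number of random elements to generate a finite group, \textit{J. Algebra} \textbf{257} (2002), 452--459.

\bibitem[Lu2]{Lu2} A. Lubotzky, Dynamics of $\Aut(F_n)$ actions on group presentations and representations, in: \textit{Geometry, Rigidity, and Group Actions}, University of Chicago Press, 2011, 609--643.

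\bibitem[LP]{LP} A. Lubotzky, I. Pak, The product replacement algorithm and Kazhdan's property (T), \textit{J. Amer. Math. Soc.} \textbf{14} (2001), 347--363.

\bibitem[NN]{NN} B.H. Neumann, H. Neumann, Zwei Klassen charakteristischer Untergruppen und ihre Faktorgruppen, \textit{Math. Nachr.} \textbf{4} (1951), 106--125.

\bibitem[P1]{P1} I. Pak, What do we know about the product replacement algorithm?, in: \textit{Groups and Computation III}, de Gruyter, Berlin, 2001, 301--347.

\bibitem[P2]{P2} I. Pak, On the graph of generating sets of a simple group, preprint, 1999.

\bibitem[PS]{PS} C.E. Praeger, J. Saxl, On the orders of primitive permutation groups, \textit{Bull. London Math. Soc.} \textbf{12} (1980), 303--307.

\bibitem[PyS]{PyS} L. Pyber, A. Shalev, Asymptotic results for primitive permutation groups, \textit{J. Algebra} \textbf{188} (1997), 103--124.

\bibitem[Sc]{Sc} L.L. Scott, Representations in characteristic $p$, in: \textit{The Santa Cruz Conference on Finite Groups}, Proc. Sympos. Pure Math. \textbf{37}, Amer. Math. Soc., 1980, 319--331.

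\bibitem[W]{W} J. Whiston, Maximal independent generating sets of the symmetric group, \textit{J. Algebra} \textbf{232} (2000), 255--268.

\end{thebibliography}
\end{document}
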